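\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bc}{\mathbf c}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The secondary term for $a^2+p^2$]{The secondary term for sums of a square and the square of a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Granville, Sabuncu and Sedunova proved that the count of integers $a^2+p^2\le x$, with $p$ prime, falls short of $\frac\pi2\cdot\frac x{\log x}$ by a secondary term, which they determined up to powers of $\log\log x$. We show that its order of magnitude is
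\[
\frac{x}{(\log x)^{1+\delta}\sqrt{\log\log x}},
\]
where $\delta$ is the multiplication table constant, and that it lies between $0.77$ and $1.05$ times an explicit expression. This disproves their conjectured asymptotic formula, which omits a random Euler product. We prove the corrected formula for integers with a prime factor $>\sqrt x$.
\end{abstract}

\maketitle

\section{Introduction}

Ford \cite{Fo}, refining work of Erd\H os \cite{Er}, proved that the $N$-by-$N$ multiplication table has $\asymp N^2(\log N)^{-\delta}(\log\log N)^{-3/2}$ distinct entries, where $\delta=1-\frac{1+\log\log2}{\log2}=0.086\dots$. Granville, Sabuncu and Sedunova \cite{GSS} met the same constant in an additive problem. Let $r_1(n)$ count the representations $n=a^2+p^2$ with $a\ge1$ and $p$ prime. Let $N_0(x)$ count the $n\le x$ with $r_1(n)\ge1$, and for $r\ge1$ let $N_r(x)$ count those with $r_1(n)=r$. They proved that
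\[
N_0(x)=\frac\pi2\cdot\frac x{\log x}-\frac{x(\log\log x)^{O(1)}}{(\log x)^{1+\delta}},
\]
and estimated $N_1(x)$ and $N_2(x)$ with the same precision.

They also made a precise conjecture. Put
\[
L=\log\log x,\quad \lambda=\frac1{\log2},\quad \tau=\log_2\lambda,\quad t=\lambda L,\quad \cM(x)=\frac{x}{(\log x)^{1+\delta}\sqrt L},
\]
where $\log_2$ is the logarithm to base $2$. Let $g_0(\mu)=e^{-\mu}-1+\mu$ and $g_r(\mu)=e^{-\mu}\mu^r/r!$ for $r\ge2$, and define
\[
F_g(\beta)=\sum_{j\in\Z}(2^j\beta)^{-1-\tau}g(2^j\beta),\qquad \psi_r(t)=\kappa F_{g_r}(2^{1-t}),
\]
with $\kappa=0.29\dots$ as in \eqref{eq:NK} below. The $\psi_r$ are continuous, positive and $1$-periodic. The conjecture is that the secondary term of $N_0(x)$ is $\sim\psi_0(t)\cM(x)$, and that $N_r(x)\sim\psi_r(t)\cM(x)$ for $r\ge2$. (Up to a constant, the function that they predict for $N_1$ also occurs in Green and Sawhney's work \cite{GS2} on permutations, as noted in \cite{Go}.)

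We shall see that this overlooks the dependence of $r_1(n)$ on the quadratic character of $n$ at small primes. Let $\chi$ be the non-principal character mod $4$. Put $\sigma_2(n)=1$ for odd $n$ and $\sigma_2(n)=2$ for even $n$, and for odd $p$ put
\[
\sigma_p(n)=\frac p{p-1}\Big(1-\frac2{p-\chi(p)}\Big)\ \text{ if }\Big(\frac np\Big)=1,\qquad \sigma_p(n)=\frac p{p-1}\ \text{ otherwise}.
\]
Given $\rho>0$, let $\sigma_p$ be independent random variables, each taking the same two values as $\sigma_p(n)$. The first value has probability $\frac23$ if $p=2$, $\frac12$ if $p\equiv3\pmod4$, and $\frac{p-1}{2(p-1+2\rho)}$ if $p\equiv1\pmod 4$. Since $\sigma_p=1+O(1/p)$ and $\E\sigma_p=1+O(1/p^2)$, the product $\fS_\rho=\prod_p\sigma_p$ converges to a positive limit, almost surely and in every $L^s$ with $s<\infty$. With $\fS=\fS_\lambda$ we define
\[
\Psi_r(t)=\E\big[\fS^{1+\tau}\psi_r(t-\log_2\fS)\big],
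\]
which is again continuous, positive and $1$-periodic.

\begin{thm}\label{thm:1}
For all sufficiently large $x$,
\[
0.77\,\Psi_0(t)\cM(x)\le\frac\pi2\cdot\frac x{\log x}-N_0(x)\le1.05\,\Psi_0(t)\cM(x).
\]
In particular the secondary term has order of magnitude $\cM(x)$. Moreover $\Psi_0>2\psi_0$, so the asymptotic formula conjectured in \cite{GSS} is false.
\end{thm}

Let $P(n)$ be the largest prime factor of $n$, and let
\[
\Theta(\rho)=\rho\int_0^{1/2}\frac{u^{\rho-1}}{1-u}\,du,\qquad \Theta=\Theta(\lambda)=0.5406\dots.
\]

\begin{thm}\label{thm:2}
We have $\frac\pi2\cdot\frac x{\log x}-N_1(x)\asymp\cM(x)$. For each fixed $r\ge2$ we have $N_r(x)\asymp_r\cM(x)$, and
\[
\#\{n\le x:\ r_1(n)=r,\ P(n)>\sqrt x\}\sim\Theta\,\Psi_r(t)\cM(x).
\]
There is no $r\ge2$ for which $N_r(x)\sim\psi_r(t)\cM(x)$.
\end{thm}

Oscillation of the kind predicted in \cite{GSS} does occur.

\begin{thm}\label{thm:3}
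There is a continuous, positive, non-constant, $1$-periodic function $\Phi$, given by \eqref{eq:Phi}, such that
\[
\lim_{r\to\infty}\limsup_{x\to\infty}\bigg|\frac{\#\{n\le x:r_1(n)\ge r\}}{r^{-1-\tau}\cM(x)}-\Phi(t+\log_2r)\bigg|=0 .
\]
Hence $\#\{n\le x:r_1(n)\ge r\}/\cM(x)$ has no limit when $r$ is large and fixed.
\end{thm}

These results come from asymptotic formulas for factorial moments. Let $\cN$ be the set of integers divisible neither by $4$ nor by any prime $\equiv3\pmod4$, and let $\omega^*(n)$ be the number of distinct odd primes dividing $n$. Write
\[
\cN_k=\{n\le x:n\in\cN,\ \omega^*(n)=k\},\qquad \cN_k^+=\{n\in\cN_k:P(n)>\sqrt x\},
\]
and $(r)_s=r(r-1)\cdots(r-s+1)$.

\begin{thm}\label{thm:4}
Suppose that $k/L\to\rho\in(0,\infty)$. Let $\cA=\cN_k$ and $s\in\{1,2\}$, or let $\cA=\cN_k^+$ and let $s\ge1$ be any fixed integer. Let $a$ be a fixed function of finitely many of the $\sigma_p$, and let $a(n)$ be its value at $(\sigma_p(n))_p$. Then
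\[
\frac1{|\cA|}\sum_{n\in\cA}a(n)\,(r_1(n))_s=\Big(\frac{2^{k+1}}{\log x}\Big)^s\big(\E[a\,\fS_\rho^s]+o(1)\big).
\]
\end{thm}

For $s=2$ this gives an asymptotic formula for the sum estimated up to a factor $L^{O(1)}$ in \cite[Theorem 3]{GSS}. Daniel \cite{Da} evaluated the second moment without a condition on $k$, and the first moment is close in spirit to the work of Fouvry and Iwaniec \cite{FI}.

Our upper bounds sieve the largest prime factor, as in Sabuncu \cite{Sa} and \cite{GSS}. Gou \cite{Go} recently made this method sharp for the moments of sums of two prime squares, by retaining the decay that comes from smooth numbers, and we retain it too. For the asymptotics we adapt the method of Green and Sawhney \cite{GS1}, who bounded bilinear sums over $\Z[i]$ by Gowers norms. This rests on the concatenation arguments of Kuca \cite{Ku} and Kravitz, Kuca and Leng \cite{KKL}, and on a theorem of Leng \cite{Le}. The passage from an average of singular series to a Poisson law goes back to Gallagher \cite{Ga}.

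\subsection*{Revised conjecture}
We expect that $\frac\pi2\cdot\frac x{\log x}-N_0(x)\sim\Psi_0(t)\cM(x)$, and that $N_r(x)\sim\Psi_r(t)\cM(x)$ for each fixed $r\ge2$. We have not proved this; the last section explains what is missing.

\subsection{Notation and sums of two squares}
We write $Nz=|z|^2$. For $n\in\cN$ let $Z(n)$ be the set of $z\in\Z[i]$ with $Nz=n$ and $(\Re z,\Im z)=1$, so that $|Z(n)|=4\cdot2^{\omega^*(n)}$. There are $O(\sqrt xL)$ representations $a^2+p^2\le x$ with $p\mid a$, and $r_1(n)\le x^{o(1)}$. We may therefore ignore these throughout, and take $n\in\cN$ and
\[
r_1(n)=\tfrac14\#\{z\in Z(n):|\Re z|\text{ is prime}\}.
\]
A Gaussian prime is \emph{primary} if it is $\equiv1\pmod{2+2i}$. A quantity is \emph{negligible} if it is $O_A((\log x)^{-A})$ for every $A$. We put $X=\lfloor\sqrt x\rfloor$, and for $h\in\Z$ we define
\[
\nu_y(h)=\prod_{p\le y}\frac p{p-1}1_{p\nmid h},\qquad \Lambda'(h)=\log|h|\cdot1_{|h|\text{ is a prime in }(x^{1/4},X]}.
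\]
Note that $\Lambda'\ll\nu_{x^{1/10}}$. Constants are not claimed to be effective.

\section{Known results}

From \cite[\S4]{GSS} we take
\begin{gather}
\sum_{n\le x}r_1(n)=\frac\pi2\cdot\frac x{\log x}+O\Big(\frac{xL}{(\log x)^2}\Big),\label{eq:first}\\
\sum_{n\in\cN_k}(r_1(n))_2\ll\frac{xL^{O(1)}}{(\log x)^3}\frac{(2L)^k}{k!}\qquad(k\ll L).\label{eq:crude}
\end{gather}

We use the fundamental lemma of the sieve \cite[Theorem 18.11]{Ko} as follows. Suppose that, for squarefree $d$, the number of elements of a finite set that are removed by every $p\mid d$ is $g(d)Y+r_d$. Here $g$ is multiplicative and $0\le g(p)\le\min(C/p,1-1/C)$. Then for $v\ge1$ the number that survive all $p\le y$ is
\begin{equation}\label{eq:FL}
Y\prod_{p\le y}(1-g(p))\cdot(1+O_C(e^{-v}))+O\Big(\sum_{d\le y^v}|r_d|\Big).
\end{equation}

The Siegel--Walfisz theorem for $\Z[i]$ \cite{Mi} states that, for fixed $A$ and $1\le d\le(\log U)^A$, each reduced class mod $d$ contains
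\begin{equation}\label{eq:SW}
\frac{4\operatorname{li}(U)}{|(\Z[i]/d)^*|}+O_A\Big(\frac U{(\log U)^A}\Big)
\end{equation}
Gaussian primes of norm at most $U$. The inert primes may be omitted.

Let $G=\Z/10X\Z$, and regard functions supported on $[-X,X]$ as functions on $G$. With $Q=\exp((\log X)^{1/10})$, the Gowers norms satisfy
\begin{equation}\label{eq:Leng}
\|(\Lambda-\nu_Q)1_{[1,X]}\|_{U^J(G)}\ll_{J,A}(\log X)^{-A}
\end{equation}
for all $J$ and $A$. This is Leng's theorem \cite[Theorem 6]{Le}, which uses the inverse theorem of \cite{LSS}, combined with \cite[Theorem 2.5]{TT} and Siegel's bound; see \cite[\S4]{MTW}. We lower the level $Q$ as in \cite{TT}.

\begin{lemma}\label{lem:gowers}
Fix $J$ and $B'>0$, and let $y=(\log x)^{B'}$. Then
\[
\|(\Lambda'-\nu_y)1_{[-X,X]}\|_{U^J(G)}\ll y^{-1/2^J}.
\]
\end{lemma}

\begin{proof}
Both functions are even, and $\Lambda'=\Lambda$ at all but $O(\sqrt X)$ points of $[1,X]$. By \eqref{eq:Leng} it suffices to treat $(\nu_Q-\nu_y)1_{[1,X]}$. Expand the $2^J$th power of its norm as an alternating sum. Each term is a sum, over the $(n,\mathbf h)\in\Z^{J+1}$ in one fixed convex body, of a product of factors $\nu_Q(n+\omega\cdot\mathbf h)$ or $\nu_y(n+\omega\cdot\mathbf h)$, one for each $\omega\in\{0,1\}^J$. By \eqref{eq:FL} at level $X^{1/10J}$, the term equals the normalized volume times a product of local factors, with a negligible error. The forms are pairwise independent modulo every prime, so each local factor is $1+O_J(p^{-2})$. The factors with $p\le y$ are the same in all terms. Hence the alternating sum is $O(1/y)$.
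\end{proof}

\section{Integers with a given number of prime factors}

Selberg's method, applied to the series
\[
\sum_{n\in\cN}\frac{(2\xi)^{\omega^*(n)}}{n^s}=\Big(1+\frac1{2^s}\Big)\prod_{p\equiv1\,(4)}\Big(1+\frac{2\xi}{p^s-1}\Big),
\]
shows (see \cite[\S3]{GSS} and \cite[Ch.~II.6]{Te}) that, uniformly for $k\asymp L$,
\begin{equation}\label{eq:Selberg}
|\cN_k|\sim c_{k/L}\frac x{\log x}\frac{(L/2)^{k-1}}{(k-1)!},
\end{equation}
where
\[
c_\rho=\frac{3}{2^{\rho+2}\Gamma(\rho+1)}\prod_{p>2}\Big(1+\frac{(1+\chi(p))\rho}{p-1}\Big)\Big(1-\frac1p\Big)^\rho.
\]
Let $K=\lfloor t\rfloor$ and $\beta=2^{K+1}/\log x=2^{1-\{t\}}$. For fixed $j\in\Z$, Stirling's formula gives
\begin{equation}\label{eq:NK}
|\cN_{K+j}|\sim\kappa(2^j\beta)^{-1-\tau}\cM(x),\qquad\kappa=c_\lambda(2\lambda)^{3/2}/\sqrt\pi .
\end{equation}

For $k\asymp L$ we have $|\cN_k|\ge x(\log x)^{-O(1)}$. The standard bound for smooth numbers then shows that, outside a negligible proportion of $\cN_k$,
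\begin{equation}\label{eq:typical}
n>xe^{-L^2},\qquad n=mq\ \text{ with }\ q=P(n)>x^{1/L}\ \text{ and }\ q\nmid m.
\end{equation}

\begin{lemma}\label{lem:count}
Suppose that $k/L\to\rho>0$. Then $|\cN_k^+|\sim\Theta(\rho)|\cN_k|$. For fixed $w$, and $n$ uniform in $\cN_k$ or in $\cN_k^+$, the vector $(\sigma_p(n))_{p\le w}$ converges in law to $(\sigma_p)_{p\le w}$.
\end{lemma}

\begin{proof}
Let $W=\prod_{p\le w}p$ and $d\mid W$, $d\in\cN$. Imposing $(n,W)=d$ replaces each Euler factor with $p\mid W$ by one of its two summands. It therefore multiplies \eqref{eq:Selberg} by the corresponding proportion at $s=1$, $\xi=\rho$. So in the limit the events $p\mid n$ are independent, with probability $\frac13$ for $p=2$ and $\frac{2\rho}{p-1+2\rho}$ for $p\equiv1\pmod4$.

Let $\cN_{k,d}$ be the part of $\cN_k$ with $(n,W)=d$. The elements of $\cN_k^+\cap\cN_{k,d}$ are the $mq$ with $m\in\cN$, $\omega^*(m)=k-1$, $(m,W)=d$, and $q\equiv1\pmod 4$ a prime in $(\sqrt x,x/m]$. Uniformly for $\epsilon\le u\le\frac12$, the number of such $m\le x^u$ is $\sim2\rho u^{\rho-1}x^{u-1}|\cN_{k,d}|$. If $m=x^u$ with $u\le\frac12-\epsilon$, there are $\sim x^{1-u}/(2(1-u)\log x)$ choices of $q$. The $m>x^{1/2-\epsilon}$ contribute $O(\epsilon|\cN_k|)$, and the $m\le x^\epsilon$ contribute
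\[
\ll\frac x{\log x}\frac{(\frac12L+\frac12\log\epsilon+O(1))^{k-1}}{(k-1)!}\ll\epsilon^{\rho/2}|\cN_k|.
\]
Partial summation now gives $|\cN_k^+\cap\cN_{k,d}|\sim\Theta(\rho)|\cN_{k,d}|$.

Finally let $e>1$ be an odd divisor of $W/d$. Using \eqref{eq:typical}, sum $(\frac{mq}e)$ over $q$ for each fixed $m$. By the prime number theorem for progressions, $(\frac ne)$ has negligible mean on both sets. So the symbols $(\frac np)$, for odd $p\mid W/d$, are asymptotically independent and uniform.
\end{proof}

\section{Upper bounds for the factorial moments}\label{sec:upper}

Fix $B\ge1$ and $\ell\ge2$, on which implied constants may depend, and let $L/B\le k\le BL$. Choose $n\in\cN_k$ uniformly, and then $z_1,\dots,z_\ell\in Z(n)$ uniformly and independently. Let $\cD$ be the event that the $|\Re z_j|$ are distinct; it fails with probability $O(2^{-k})$. For $0\le s\le\ell$ and an even function $f$, put
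\[
\Pi(f)=1_\cD\prod_{j\le s}f(\Re z_j).
\]
Each tuple has probability at most $(\log x)^{O(1)}/x$, and each $z_j$ lies in at most $(\log x)^{O(1)}$ tuples. So the event that some $|\Re z_j|\le Xe^{-L^2}$ is negligible. For $s\ge1$, $\ell=\max(s,2)$ and $0\le a(n)\le1$, it follows that
\begin{equation}\label{eq:translate}
\E[a(n)\Pi(\Lambda')]=(1+o(1))\Big(\frac{\log x}{2^{k+1}}\Big)^s\E[a(n)(r_1(n))_s]+\text{negligible}.
\end{equation}

Assume \eqref{eq:typical}. Choose one of the eight Gaussian primes $\varpi$ of norm $q$ at random, and replace each $z_j$ by whichever of $z_j,\bar z_j$ is divisible by $\varpi$. The real parts do not change. Now $z_j=\varpi c_j$, where the $c_j$ are independent and uniform in $Z(m)$. The event $\cD$ says that $c_i\ne\pm c_j$ for $i\neq j$. Write $\bc=(c_1,\dots,c_\ell)$ and
\[
D=D(\bc)=m\prod_{i<j}|\Im(c_i\bar c_j)|,
\]
so that $1\le D\le x^{\ell^2}$ on $\cD$. Let $d(\bc)$ be the product of those odd prime powers $p^e\,\|\,m$ for which $c_1$ and $c_2$ are divisible by different primes above $p$.

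\subsection{An independent model for $\bc$}
Let $S=\sum_{p\le x,\ p\equiv1\,(4)}\frac1{p-1}=\frac12L+O(1)$. Make the following independent choices.
\begin{itemize}
\item Prime powers $p_b^{e_b}$ for $1\le b\le k-1$, where $p^e$ has probability $1/(Sp^e)$ for $p\le x$, $p\equiv1\pmod4$ and $e\ge1$.
\item An exponent $e_0$, equal to $1$ with probability $\frac13$ and to $0$ otherwise.
\item For each $j\le\ell$, a uniform unit $\epsilon_j$, and for each $b$ a uniform choice $\varpi_{b,j}$ of one of the two primary primes above $p_b$.
\end{itemize}
Put $c_j=\epsilon_j(1+i)^{e_0}\prod_b\varpi_{b,j}^{e_b}$ and $m=Nc_j$. Let $\E'$ and $\Prob'$ refer to this model, restricted (without renormalizing) to the event that the $p_b$ are distinct, $m\le x$, and $c_i\ne\pm c_j$ for $i\ne j$. Each such $\bc$ has mass
\begin{equation}\label{eq:mass}
\frac23\cdot\frac{(k-1)!}{S^{k-1}m}|Z(m)|^{-\ell}\asymp\frac{x}{m\log x}\cdot\frac{|Z(m)|^{-\ell}}{|\cN_k|}.
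\end{equation}

\begin{lemma}\label{lem:model}
\textup{(a)} For fixed $C\geq1$ and $w\ge2$,
\[
\E'\Big[\prod_{p\mid D,\ p>w}(1+C/p)-1\Big]\ll_Cw^{-1/2}+o(1).
\]
\textup{(b)} There is $c=c(B)>0$ such that, for fixed $\eta\in(0,\frac12)$, each of $\frac{\log m}{\log x}$ and $\frac{\log d(\bc)}{\log x}$ lies in a given interval of length $4\eta$ with $\Prob'$-probability $\ll\eta^c+o(1)$.
\end{lemma}

\begin{proof}
Call $b$ \emph{useful above $y$} if $e_b=1$, $p_b>y$ and $\varpi_{b,1}\ne\varpi_{b,2}$. In both parts we drop the restriction in $\Prob'$. We then condition on the set of useful indices, and on all the choices except those at the first useful index.

(a) Let $2<p\le(\log x)^2$. Clearly $\Prob'(p\mid m)\le k/(S(p-1))\ll1/p$. An index is useful above $\exp(\sqrt{\log x})$ with probability $\frac14+o(1)$, so with probability $1-O((\log x)^{-c})$ some index is useful. After conditioning, $c_1\bar c_2=g\varpi^2$, where $g$ is fixed and $\varpi$ is a primary prime with weight proportional to $1/N\varpi$. If $p\nmid m$ then $g$ is a unit mod $p$, and $p\mid\Im(g\varpi^2)$ confines $\varpi$ to $O(p)$ classes mod $p$. By \eqref{eq:SW} this has probability $O(1/p)$. The other pairs $c_i,c_j$ are alike, so
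\begin{equation}\label{eq:pD}
\Prob'(p\mid D)\ll1/p+(\log x)^{-c}.
\end{equation}

For any finite set $\mathcal P$ of primes we have
\[
\prod_{p\in\mathcal P}(1+C/p)-1\ll_C\sum_{p\in\mathcal P}\frac{(\log p)^C}p.
\]
This is clear if $\sum_{\mathcal P}1/p\le1$. Otherwise let $y\in\mathcal P$ be maximal with $\sum_{p\in\mathcal P,\,p\ge y}1/p\ge1$. The left side is then $\ll(\log y)^C$, while the right side is at least $(\log y)^C$. Apply this to the primes $p>w$ dividing $D$. Those exceeding $(\log x)^2$ number $O(\log x)$ and contribute $o(1)$. For the others use \eqref{eq:pD}.

(b) An index is useful above $x^{\sqrt\eta}$ with probability $\sim\log(1/\eta)/4L$, so the probability that none is useful is $\ll\eta^c$. After conditioning, $\log p_b/\log x$ must lie in a given subinterval of $[\sqrt\eta,1]$ of length at most $4\eta$. By Mertens' theorem this has probability $\ll\sqrt\eta+o(1)$.
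\end{proof}

\subsection{Sieving the largest prime}

\begin{prop}\label{prop:upper}
Let $0\le s\le\ell$, $2\le y\le x^{1/10}$ and $0\le T(\bc)\le(\log x)^{O(1)}$. Then, uniformly in $y$,
\[
\E[T(\bc)\Pi(\nu_y)]\ll(\E'T^3)^{1/3}+\text{negligible}.
\]
The same bound holds with $\Lambda'$ in place of $\nu_y$.
\end{prop}

\begin{proof}
Split into the ranges $x^{1/2V}<q\le x^{1/V}$, where $V\le L$ is a power of $2$. Fix $V$ and $\bc$. We may assume that $P(m)\le x^{1/V}$ and that $U:=\min(x/m,x^{1/V})$ exceeds $x^{1/2V}$. Put $y_1=x^{1/100V}$ and $y_2=\min(y,y_1)$. Then $\nu_y\ll V\log y_2$, and $\nu_y$ vanishes on multiples of primes $\le y_2$.

We sieve the $\varpi\in\Z[i]$ with $N\varpi\le U$ by primes $p>2\ell+4$. Remove those with $p\mid N\varpi$ when $p\le y_1$, and also those with $p\mid\prod_{j\le s}\Re(\varpi c_j)$ when $p\le y_2$. The first condition has density $(1+\chi(p))/p+O(p^{-2})$. The second adds at most $s$ lines mod $p$, and exactly $s$ new lines if $p\nmid D$. The remainders are $r_d\ll d\sqrt U$. So \eqref{eq:FL} with $v=1$ gives
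\[
\sum_{\varpi}\prod_{j\le s}\nu_y(\Re\varpi c_j)\ll V^{s+1}\frac U{\log x}\,\mathfrak s(\bc),\qquad\mathfrak s(\bc)=\prod_{p\mid D}\Big(1+\frac\ell p\Big),
\]
where $\varpi$ runs over the primes with $x^{1/2V}<N\varpi\le U$.

Put $\gamma=V/\log x$. Then $U\le\frac xm(mx^{1/V-1})^\gamma=e^{1-V}m^\gamma x/m$. By \eqref{eq:mass}, our range of $q$ contributes
\[
\ll V^{s+1}e^{-V}\E'\big[T\,\mathfrak s\,m^\gamma1_{P(m)\le x^{1/V}}\big].
\]
Now $\E'\mathfrak s^3\ll1$ by Lemma \ref{lem:model}(a). Since $\sum_{p\le e^{1/\gamma}}(p^{3\gamma}-1)/p\ll1$, we also have
\[
\E'\big[m^{3\gamma}1_{P(m)\le x^{1/V}}\big]\ll(1+O(1/S))^{k-1}\ll1.
\]
Apply H\"older's inequality and sum over $V$. The last assertion follows from $\Lambda'\ll\nu_{x^{1/10}}$.
\end{proof}

Taking $T=1$ and using \eqref{eq:translate}, we obtain, for fixed $s\ge1$ and $L/B\le k\le BL$,
\begin{equation}\label{eq:upper}
\sum_{n\in\cN_k}(r_1(n))_s\ll\Big(\frac{2^k}{\log x}\Big)^s|\cN_k|.
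\end{equation}

\section{Deducing the first three theorems}

In this section we assume Theorem \ref{thm:4}. Let $g(0)=g(1)=0$ and $0\le g(r)\le r$, so that also $g(r)\le(r)_2$. Consider the contribution of $\cN_k$ to $\sum_{n\le x}g(r_1(n))$.

The $k<L$ contribute $\ll xL^{O(1)}(\log x)^{-2+\log2}$ in total, by \eqref{eq:crude}. The $k>10L$ contribute at most $2^{-10L}\sum_{n\le x,\,n\in\cN}4^{\omega^*(n)}\ll x(\log x)^{-5}$. Both bounds are $o(\cM(x))$. For the remaining $k$, \eqref{eq:Selberg} and \eqref{eq:upper} bound the contribution by a constant times
\[
\frac x{(\log x)^2}\frac{L^k}{k!}\quad(k\ge K),\qquad\frac x{(\log x)^3}\frac{(2L)^k}{k!}\quad(k\le K).
\]
Both expressions are $\asymp\cM(x)$ at $k=K$, and each step away from $K$ multiplies them by at most $\frac34$. Hence
\begin{equation}\label{eq:tails}
\sum_{n\le x}g(r_1(n))=\sum_{|j|\le J}\sum_{n\in\cN_{K+j}}g(r_1(n))+O\big(((\tfrac34)^J+o(1))\cM(x)\big).
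\end{equation}

It suffices to prove our estimates along some subsequence of any given sequence $x\to\infty$. So assume that $\beta$ converges, and write $\beta$ also for its limit. Put $\cN_k^-=\cN_k\setminus\cN_k^+$. By \eqref{eq:upper} and Lemma \ref{lem:count}, every moment of $r_1(n)$ on $\cN_{K+j}^\pm$ is bounded, for each fixed $j$. Passing to a further subsequence, we may assume that for every $j$ the law of $((\sigma_p(n))_p,r_1(n))$ on $\cN_{K+j}^\pm$ converges to that of a pair $((\sigma_p)_p,R_j^\pm)$.

Theorem \ref{thm:4} holds for every $a$, so it gives
\begin{equation}\label{eq:cond}
\E\big[(R_j^\pm)_s\mid(\sigma_p)_p\big]=\mu_j^s,\qquad\mu_j:=2^j\beta\fS.
\end{equation}
This holds for every $s$ for $R_j^+$ and, by subtraction, for $s=1,2$ for $R_j^-$. The Poisson law is determined by its moments. So, given $(\sigma_p)_p$, the variable $R_j^+$ is Poisson with mean $\mu_j$. By \eqref{eq:NK} and \eqref{eq:tails},
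\begin{equation}\label{eq:limit}
\frac1{\cM(x)}\sum_{n\le x}g(r_1(n))\to\kappa\sum_{j\in\Z}(2^j\beta)^{-1-\tau}\big(\Theta\,\E g(R_j^+)+(1-\Theta)\E g(R_j^-)\big),
\end{equation}
where the terms with $R_j^+$ come from the $n$ with $P(n)>\sqrt x$. For any $h\ge0$ we have
\begin{equation}\label{eq:fold}
\sum_j(2^j\beta)^{-1-\tau}\E h(\mu_j)=\E[\fS^{1+\tau}F_h(\beta\fS)],
\end{equation}
which for $h=g_r$ is $\Psi_r(t)/\kappa$.

For odd $p$, $\E\sigma_p$ equals $\frac{p^2}{p^2-1}$ or $\frac p{p-1}(1-\frac1{p-1+2\lambda})$, and so is at least $1$. By Jensen's inequality we may discard the primes $p\ge5$ to get
\begin{equation}\label{eq:203}
\E\fS^{1+\tau}\ge\frac{2+2\lambda}3\cdot\frac{(3/4)^{1+\tau}+(3/2)^{1+\tau}}2>2.03 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Take $g(r)=\max(r-1,0)$. By \eqref{eq:first}, the secondary term equals $\sum_{n\le x}g(r_1(n))+o(\cM(x))$. If $R$ is Poisson with mean $\mu$, then $\E g(R)=g_0(\mu)$.

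Suppose instead that we only know $\E R=\mu$ and $\E(R)_2=\mu^2$. Then $h_-(\mu)\le\E g(R)\le h_+(\mu)$, where $h_-(\mu)=\max(\mu-1,0)$ and
\[
h_+(\mu)=\begin{cases}\mu^2/2&\text{if }\mu\le1,\\ \mu/3+\mu^2/6&\text{if }1\le\mu\le2,\\ \mu-2/3&\text{if }\mu\ge2.\end{cases}
\]
The lower bound is Jensen's inequality. The upper bounds follow respectively from $g(r)\le\frac12(r)_2$, from $g(r)\le\frac13r+\frac16(r)_2$, and from $\Prob(R\ge1)\ge\mu/(1+\mu)$.

Each $F_h(\beta)$ is unchanged on doubling $\beta$. Since $2^{-\tau}=\log2$, for $1\le\beta\le2$ we have
\begin{align*}
F_{h_-}(\beta)&=\frac{\beta^{-\tau}}{1-\log2}-\frac{2\beta^{-1-\tau}}{2-\log2},\\
F_{h_+}(\beta)&=\Big(\frac1{4\log2-2}+\frac16\Big)\beta^{1-\tau}+\Big(\frac13+\frac{\log2}{1-\log2}\Big)\beta^{-\tau}-\frac{2\log2}{6-3\log2}\beta^{-1-\tau}.
\end{align*}
On $[1,2]$ the first function increases and then decreases, and the second is convex in $\log\beta$. Evaluating at $\beta=1$ gives $F_{h_-}>1.728$ and $F_{h_+}<3.7$.

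The Mellin transform of $g_0$ is $\Gamma(s)$ for $-2<\Re s<-1$, so
\[
F_{g_0}(\beta)=\lambda\sum_{j\in\Z}\Gamma(-1-\tau-2\pi ij\lambda)\beta^{2\pi ij\lambda}.
\]
The term $j=0$ is $3.3542\dots$, and the others have total modulus less than $10^{-6}$. Thus $3.354<F_{g_0}<3.355$.

By \eqref{eq:fold}, the limit in \eqref{eq:limit} divided by $\Psi_0(t)$ lies between
\[
\Theta+(1-\Theta)\frac{1.728}{3.355}>0.776\quad\text{and}\quad\Theta+(1-\Theta)\frac{3.7}{3.354}<1.048 .
\]
Finally, \eqref{eq:203} gives $\Psi_0/\psi_0>2.03\cdot3.354/3.355>2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The asymptotic formula is the $R^+$ part of \eqref{eq:limit}, with $g$ the indicator function of $r$. It implies $N_r(x)\gg_r\cM(x)$. By \eqref{eq:tails} we have $\sum_{r\ge2}rN_r(x)\ll\cM(x)$, and by \eqref{eq:first} this sum is $\frac\pi2\cdot\frac x{\log x}-N_1(x)+o(\cM(x))$. This gives all the orders of magnitude.

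If $N_r(x)\sim\psi_r(t)\cM(x)$, then $\Theta\Psi_r\le\psi_r$ everywhere. Integrating over a period gives $\Theta\,\E\fS^{1+\tau}\le1$. This contradicts \eqref{eq:203}, as $\Theta>0.54$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $g$ be the indicator function of $[r,\infty)$. Suppose that $\E R=\mu$ and $\E(R)_2=\mu^2$, and put $v=\mu/r$. The inequalities of Markov and Chebyshev give
\[
|\Prob(R\ge r)-1_{v\ge1}|\le e_r(v):=\min\Big(1,\,2v^2,\,\frac v{r(v-1)^2}\Big).
\]
Summing a geometric series, the limit in \eqref{eq:limit} is therefore $r^{-1-\tau}$ times
\[
\Phi(t+\log_2r)+O\big(\E[\fS^{1+\tau}F_{e_r}(\beta\fS/r)]\big),
\]
where
\begin{equation}\label{eq:Phi}
\Phi(t)=\frac\kappa{1-2^{-1-\tau}}\E\big[\fS^{1+\tau}2^{-(1+\tau)\{\log_2\fS-t\}}\big].
\end{equation}

The functions $F_{e_r}(2^u)$ are uniformly bounded. As $r\to\infty$ they tend to $0$ uniformly for $u$ bounded away from $\Z$. No $\sigma_p$ has an atom of mass greater than $\frac34$, so by L\'evy's theorem \cite[Ch.~III.2]{Te} the law of $\log\fS$ has no atoms. Hence the error tends to $0$ uniformly in $\beta$, and $\Phi$ is continuous.

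The integral $\int_0^1\Phi(t)e^{2\pi it}dt$ is a non-zero multiple of $\prod_p\E\sigma_p^{1+\tau+2\pi i\lambda}$, whose factors are $1+O(p^{-2})$. The factor at $2$ is positive. For odd $p$ the larger value of $\sigma_p$ has probability at least $\frac12$, so that factor is not zero either. Thus $\Phi$ is not constant.
\end{proof}

The next three sections prove Theorem \ref{thm:4}.

\section{Averages of box norms}

Let $h_1,\dots,h_I$ be independent random variables. Suppose that $F$ and $b_1,\dots,b_I$ are real functions of them, with $|b_j|\le1$ and $b_j$ not depending on $h_j$. Then $I$ applications of Cauchy--Schwarz give
\begin{equation}\label{eq:box}
\big|\E Fb_1\cdots b_I\big|^{2^I}\le\E\prod_{\omega\in\{0,1\}^I}F(h_1^{\omega_1},\dots,h_I^{\omega_I}),
\end{equation}
where $h_j^0,h_j^1$ are independent copies of $h_j$.

For a probability measure $\mu$ on $G$, let $\tilde\mu$ be the law of the difference of two independent samples from $\mu$. For $f:G\to[-1,1]$ put $\partial_hf(y)=f(y)f(y+h)$, and
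\[
[f]_{\mu_1,\dots,\mu_I}=\E_{y\in G}\E_{h_j\sim\tilde\mu_j}\partial_{h_1}\cdots\partial_{h_I}f(y).
\]
This is also the average over $y$ of the right side of \eqref{eq:box}, with $F=f(y+\sum h_j)$ and $h_j\sim\mu_j$. It is symmetric in the measures, and
\begin{equation}\label{eq:rec}
[f]_{\mu_1,\dots,\mu_I}=\E_{h_I\sim\tilde\mu_I}[\partial_{h_I}f]_{\mu_1,\dots,\mu_{I-1}},\qquad[f]_\mu=\sum_\xi|\hat f(\xi)|^2|\hat\mu(\xi)|^2,
\end{equation}
where $\hat f$ is normalized as an average and $\hat\mu(0)=1$. So it lies in $[0,1]$, and does not increase when some $\mu_j$ is replaced by $\tilde\mu_j$. Writing $G^J$ for $J$ copies of the uniform measure, we have $[f]_{G^J}=\|f\|_{U^J(G)}^{2^J}$.

We need a variant of the concatenation theorems in \cite{Ku,KKL}. The doubling step in its proof is theirs.

\begin{lemma}\label{lem:concat}
Let $I\ge1$ and let $r$ be a power of $2$. There exist $J$ and $c\in(0,1]$, depending only on $I$ and $r$, with the following property. Suppose that $\mu_1^\iota,\dots,\mu_I^\iota$ depend on a random index $\iota$, and that
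\[
\sum_\xi\big(\E_\iota|\hat\mu_j^\iota(\xi)|^2\big)^r\le C_0\qquad(1\le j\le I).
\]
Then $\E_\iota[f]_{\mu_1^\iota,\dots,\mu_I^\iota}\le C_0[f]_{G^J}^c$ for every $f:G\to[-1,1]$.
\end{lemma}

\begin{proof}
Let $\epsilon=\E_\iota[f]_{\mu_1^\iota,\dots,\mu_I^\iota}$, and let $\boldsymbol\mu^\iota$ denote the list $\mu_2^\iota,\dots,\mu_I^\iota$. We first show that, for an independent copy $\iota'$ of $\iota$,
\begin{equation}\label{eq:double}
\epsilon^{2^{2I-1}}\le\E_{\iota,\iota'}[f]_{\mu_1^\iota*\mu_1^{\iota'},\,\boldsymbol\mu^\iota,\,\boldsymbol\mu^{\iota'}}.
\end{equation}
Remove the factor $f(y)$ by Cauchy--Schwarz. This gives
\[
\epsilon^2\le\E_{\iota,\iota'}\E_y\E_{\mathbf h,\mathbf h'}\prod_{\omega\ne0}f(y+\omega\cdot\mathbf h)f(y+\omega\cdot\mathbf h'),
\]
with $h_j\sim\tilde\mu_j^\iota$ and $h_j'\sim\tilde\mu_j^{\iota'}$. Replace $y$ by $y-\sum_{j\ge2}(h_j+h_j')$. Every factor now omits one of the $2I-2$ variables $h_j,h'_j$ with $j\ge2$, except for the two factors with $\omega=(1,0,\dots,0)$. By \eqref{eq:box} in these variables, H\"older's inequality, and the monotonicity noted above,
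\[
\epsilon^{2^{2I-1}}\le\E_{\iota,\iota'}\E_{h_1,h_1'}[f(\cdot+h_1)f(\cdot+h_1')]_{\boldsymbol\mu^\iota,\,\boldsymbol\mu^{\iota'}}.
\]
(If $I=1$, the bracket means the average over $G$.) This is \eqref{eq:double}, because $h_1'-h_1$ has law $\tilde\mu_1^\iota*\tilde\mu_1^{\iota'}$.

The proof of \eqref{eq:double} did not use the hypothesis. We may therefore iterate it, with $(\iota,\iota')$ as the new index. After $\log_2r$ steps we have
\[
\epsilon^{O(1)}\le\E_{\iota_1,\dots,\iota_r}[f]_{\mu,\,\boldsymbol\mu^{\iota_1},\dots,\boldsymbol\mu^{\iota_r}},\qquad\mu=\mu_1^{\iota_1}*\dots*\mu_1^{\iota_r}.
\]
By hypothesis $\E\sum_\xi|\hat\mu(\xi)|^2\le C_0$. Also $[g]_\mu^2\le[g]_{G^2}\sum_\xi|\hat\mu(\xi)|^2$ for any $g$, since $[g]_{G^2}=\sum_\xi|\hat g(\xi)|^4$. So \eqref{eq:rec} and Cauchy--Schwarz give
\[
\epsilon^{O(1)}\le C_0\,\E_{\iota_1,\dots,\iota_r}[f]_{G^2,\,\boldsymbol\mu^{\iota_1},\dots,\boldsymbol\mu^{\iota_r}}.
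\]

This settles $I=1$, and we continue by induction on $I$. Only the block $\boldsymbol\mu^{\iota_1}$ depends on $\iota_1$. Use \eqref{eq:rec} to absorb all the other measures into derivatives of $f$, apply the case $I-1$, and average using Jensen's inequality. This replaces the block by copies of $G$, at the cost of a factor $C_0$ and a fixed exponent. Doing the same for each block gives $\epsilon^{O(1)}\le C_0^{O(1)}[f]_{G^J}$. As $\epsilon\le1\le C_0$, the lemma follows on taking a suitable root.
\end{proof}

\section{Bilinear sums}

\begin{prop}\label{prop:II}
Fix $1\le s\le\ell$ and $\eta,A,B>0$. There is $B'$ such that the following holds with $y=(\log x)^{B'}$. Let $|\alpha(u)|\le1$ for $u\in\Z[i]$. Let $|\alpha'(\bc)|\le1$, with $\alpha'$ supported on those $\bc\in Z(m)^\ell$ for which
\[
x^\eta<m\le x^{1/2-\eta},\qquad\omega^*(m)\le BL,\qquad c_i\ne\pm c_j\quad(i\ne j).
\]
Then
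\[
\sum_{\substack{u,\bc\\ mNu\le x}}\alpha(u)\alpha'(\bc)\Big(\prod_{j\le s}\Lambda'(\Re uc_j)-\prod_{j\le s}\nu_y(\Re uc_j)\Big)\ll\frac x{(\log x)^A}.
\]
\end{prop}

\begin{proof}
Telescope the difference, relabel the $c_j$, and split $m$ into dyadic ranges $(M,2M]$. It then suffices to show, for any given $A_1$, that
\begin{equation}\label{eq:goal}
\sum_{\substack{u,\ \bc\in\mathcal C\\ mNu\le x}}\alpha(u)\alpha'(\bc)\prod_{j\le s}f_j(\Re uc_j)\ll\frac x{(\log x)^{A_1}}.
\end{equation}
Here $\mathcal C$ is the set of permitted $\bc$ with $M<m\le2M$, the $f_j:\Z\to[-1,1]$ are supported on $[-X,X]$, and $f_1=(\Lambda'-\nu_y)1_{[-X,X]}/\log x$. Each $m$ gives at most $(\log x)^{O(1)}$ tuples, so $|\mathcal C|\le M(\log x)^{O(1)}$. We may assume that $|\mathcal C|\ge M(\log x)^{-A_1}$, since otherwise \eqref{eq:goal} is trivial.

By Cauchy--Schwarz in $u$, it is enough to show that
\[
\Sigma(\bc,\bc')=\sum_{Nu\le x/\max(m,m')}\ \prod_{j\le s}f_j(\Re uc_j)f_j(\Re uc_j')
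\]
has mean modulus $\ll(x/M)(\log x)^{-A_2}$ over $\iota=(\bc,\bc')\in\mathcal C^2$, for a suitable $A_2$. No exponent $O(1)$ below depends on $B'$.

Let $I=2s-1$, and list $c_2,\dots,c_s,c_1',\dots,c_s'$ as $b_1,\dots,b_I$. Adding $i\bar b_j$ to $u$ leaves $\Re(ub_j)$ unchanged, and adds $\Delta_j=-\Im(c_1\bar b_j)$ to $\Re(uc_1)$. Note that $|\Delta_j|\le2M$. Put
\[
H=\lfloor X/(M(\log x)^{A_2})\rfloor\ge x^{\eta/2}.
\]
For $1\le h_j\le H$, translating $u$ by $\sum_jh_ji\bar b_j$ in the summand changes $\Sigma$ by $O(XH)=O((x/M)(\log x)^{-A_2})$. Average over the $h_j$, and apply \eqref{eq:box} for each $u$. The resulting bound depends only on $\Re(uc_1)$. As $c_1\in Z(m)$, each value of $\Re(uc_1)$ arises from $O(X/M)$ values of $u$. So H\"older's inequality gives
\begin{equation}\label{eq:vN}
|\Sigma(\bc,\bc')|\ll\frac xM\Big([f_1]_{\mu_1^\iota,\dots,\mu_I^\iota}^{1/2^I}+(\log x)^{-A_2}\Big),
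\end{equation}
where $\mu_j^\iota$ is the law of $h\Delta_j$ for $h$ uniform in $\{1,\dots,H\}$.

We next find how $\Delta_j$ is distributed. Suppose that $b_j$ is one of $c_2,\dots,c_s$. Then $\Delta_j\ne0$, and $\Delta_j^2=(m-e)(m+e)$ with $e=\Re(c_1\bar b_j)$. So $\Delta_j$ determines $m$ up to $d_2(\Delta_j^2)$ possibilities, where $d_2$ is the divisor function. Suppose instead that $b_j$ is an entry of $\bc'$. Given $c_1$ and $\Delta_j$, it lies on a line whose lattice points are $|c_1|>\sqrt M$ apart, so it has $O(1)$ possible values. In both cases, for $\Delta\ne0$,
\[
\Prob(\Delta_j=0)\le\frac{(\log x)^{O(1)}}M,\qquad\Prob(\Delta_j=\Delta)\le\frac{d_2(\Delta^2)(\log x)^{O(1)}}M.
\]

Let $\phi=\E_\iota\tilde\mu_j^\iota$, the law of $(h-h')\Delta_j$. It is supported on $[-2HM,2HM]$ and satisfies
\[
\phi(0)\le x^{-\eta/3},\qquad\phi(n)\le\frac{d_2(|n|)^3(\log x)^{O(1)}}{HM}\quad(n\ne0).
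\]
Let $r\ge2+2/\eta$ be a fixed power of $2$. Since $|\hat\phi-\phi(0)|\le1$, Parseval's identity gives
\[
\sum_\xi\big(\E_\iota|\hat\mu_j^\iota(\xi)|^2\big)^r=\sum_\xi\hat\phi(\xi)^r\ll X\phi(0)^r+X\sum_{n\ne0}\phi(n)^2\ll(\log x)^{O(1)}.
\]
Lemmas \ref{lem:concat} and \ref{lem:gowers} now show that $\E_\iota[f_1]_{\mu_1^\iota,\dots,\mu_I^\iota}\ll(\log x)^{O(1)}y^{-c}$, with $c>0$ depending only on $s$ and $\eta$. Take $B'$ large and insert this in \eqref{eq:vN}.
\end{proof}

\section{The factorial moments}

We now prove Theorem \ref{thm:4}. We may assume that $0\le a\le1$. Use the notation of Section \ref{sec:upper}, with $\ell=\max(s,2)$, and put $a^*(n)=a(n)1_\cA(n)$. By \eqref{eq:translate} we must show that
\begin{equation}\label{eq:target}
\E[a^*\Pi(\Lambda')]=\Prob(\cA)\,\E[a\,\fS_\rho^s]+o(1).
\end{equation}
Fix a small $\eta>0$. Fix $w\ge2\ell+2$ so large that $a(n)$ depends only on $n$ modulo $W=\prod_{p\le w}p$. We shall replace $\Lambda'$ first by $\nu_y$, with $y=(\log x)^{B'}$, and then by $\nu_w$. Events of negligible probability may be ignored, since all the weights are at most $(\log x)^{O(1)}$.

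\subsection{Removing the primality conditions}
We claim that, if $B'$ is large enough in terms of $\eta$, then
\begin{equation}\label{eq:step1}
\E[a^*\Pi(\Lambda')]=\E[a^*\Pi(\nu_y)]+O(\eta^c)+o(1)
\end{equation}
for some fixed $c>0$. Put $\mathcal I=(x^\eta,x^{1/2-\eta}]$.

First let $\cA=\cN_k^+$, so that $m<\sqrt x<q$. If $m\notin\mathcal I$, then $\log m/\log x$ is within $\eta$ of $0$ or $\frac12$. By Proposition \ref{prop:upper} and Lemma \ref{lem:model}(b), such $m$ contribute $O(\eta^c)+o(1)$ to both expectations. For $m\in\mathcal I$, fix the class of $q$ mod $W$ and apply Proposition \ref{prop:II} with $u=\varpi$.

Now let $\cA=\cN_k$, so that $\ell=2$. Here we use the original $z_1,z_2$, before any conjugation. Let $d$ be the product of the odd prime powers $p^e\,\|\,n$ for which $z_1$ and $z_2$ are divisible by different primes above $p$. Let $d'$ be the product of the other odd prime powers. Conjugating $z_2$ interchanges $d$ and $d'$, so one of them is $d(\bc)$. Also $xe^{-L^2}/2<dd'\le x$.

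If neither $d$ nor $d'$ lies in $\mathcal I$, then $\log d(\bc)/\log x$ is within $2\eta$ of $0$, $\frac12$ or $1$. This again contributes $O(\eta^c)+o(1)$. The events $d\in\mathcal I$ and $d'\in\mathcal I$ are disjoint, both imply $\cD$, and they contribute equally. So suppose that $d\in\mathcal I$. In exactly four ways we can write
\[
z_1=ug_1,\quad z_2=ug_2,\qquad u\in Z(n/d),\quad g_1\in Z(d),\quad g_2\in\{\pm\bar g_1,\pm i\bar g_1\}.
\]
The variables $u$ and $(g_1,g_2)$ are linked only through the weight $a(dNu)$ and the conditions
\[
dNu\le x,\qquad\omega^*(d)+\omega^*(Nu)=k,\qquad(d,Nu)=1.
\]
Fix $\omega^*(d)$ and the class of $Nu$ mod $W$, and write the last condition as $\sum_{e\mid d,\ e\mid Nu}\mu(e)$. Each $e$ occurs for at most $x(\log x)^{O(1)}/e^2$ choices of $(u,g_1,g_2)$. So the $e$ exceeding a suitable power of $\log x$ contribute $o(1)$ to the expectations. For each remaining $e$ the variables are separated, and Proposition \ref{prop:II} applies with $(g_1,g_2)$ in place of $\bc$. This proves \eqref{eq:step1}.

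\subsection{Lowering the sieve level}
Fix $\bc$ satisfying $\cD$. The prime $\varpi$ runs over $U_0<N\varpi\le x/m$, where $U_0=\max(P(m),x^{1/L})$ if $\cA=\cN_k$, and $U_0=\max(P(m),\sqrt x)$ if $\cA=\cN_k^+$. The weight $a(mN\varpi)\prod_{j\le s}\nu_w(\Re\varpi c_j)$ depends only on $\varpi$ mod $W$.

For $p>w$, let $g(p)$ be the proportion of $h\in(\Z[i]/p)^*$ with $p\mid\prod_{j\le s}\Re(hc_j)$. Then $g(p)\le s/(p-1)$, and $g(p)=s/(p-\chi(p))$ if $p\nmid D$. Put
\[
\mathfrak T(\bc)=\prod_{w<p\le y}(1-g(p))(1-1/p)^{-s}.
\]
In each class mod $W$, apply \eqref{eq:FL} to the primes $w<p\le y$, with $v$ large and fixed. The level $y^v$ is a power of $\log x$, so \eqref{eq:SW} bounds the remainders. For every $A$ we obtain
\begin{multline*}
\sum_\varpi a(mN\varpi)\prod_{j\le s}\nu_y(\Re\varpi c_j)\\
=\mathfrak T(\bc)(1+O(e^{-v}))\sum_\varpi a(mN\varpi)\prod_{j\le s}\nu_w(\Re\varpi c_j)+O\Big(\frac x{m(\log x)^A}\Big).
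\end{multline*}
The last error makes a negligible contribution to the expectation.

We have $|\log\mathfrak T|\ll1/w+\sum_{p\mid D,\,p>w}1/p$. Hence, for some $C=C(s)$,
\[
|\mathfrak T-1|^3\ll\frac1w+\prod_{p\mid D,\ p>w}(1+C/p)-1.
\]
Apply Proposition \ref{prop:upper} with $T=|\mathfrak T-1|$ and with $T=\mathfrak T$, and use Lemma \ref{lem:model}(a). As $v$ is arbitrary, we find that
\begin{equation}\label{eq:step2}
\E[a^*\Pi(\nu_y)]=\E[a^*\Pi(\nu_w)]+O(w^{-1/6})+o(1).
\end{equation}

\subsection{The main term}
Let $W_1=W/2$, and let $\mathbb T$ be the group of elements of norm $1$ in $\Z[i]/W_1$. For each prime $p>w$ with $p\,\|\,m$, fix a primary prime $\gamma_p$ above $p$. A uniform element of $Z(n)$ can be written as
\[
z=z_0h,\qquad h=\prod_p(\bar\gamma_p/\gamma_p)^{\xi_p}.
\]
Here $z_0$ is uniform among the elements of $Z(n)$ divisible by every $\gamma_p$, and the $\xi_p\in\{0,1\}$ are uniform and independent. We have $z\equiv z_0\pmod2$, and $h$ defines an element of $\mathbb T$. For a character $\psi\neq1$ of $\mathbb T$,
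\[
\E\psi(h)=\prod_p\frac{1+\psi(\bar\gamma_p/\gamma_p)}2.
\]

The map $\gamma\mapsto\bar\gamma/\gamma$ takes $(\Z[i]/W_1)^*$ onto $\mathbb T$, as one checks at each split or inert prime. So, by \eqref{eq:SW}, in the independent model each index $b$ has probability $\gg_w1$ of giving $e_b=1$, $p_b>w$ and $\psi(\bar\gamma_{p_b}/\gamma_{p_b})\ne1$. The $\Prob'$-probability that fewer than $\sqrt L$ indices do so is $o(1)$. By Proposition \ref{prop:upper} with $s=0$, the same is true in $\cN_k$. Thus, for all but $o(|\cN_k|)$ values of $n$, the element $h$ is uniform on $\mathbb T$ up to $o(1)$.

If $h$ is uniform, then given $z_0$ the residues of $z$ modulo the odd primes $p\le w$ are independent. If $p\mid n$, then $p\nmid\Re z$. If $p\nmid n$, then $z$ is uniform among the $p-\chi(p)$ residues of norm $n$, and $1+(\frac np)$ of these have real part $0$. Finally, $\Re z_0$ is odd with probability $\frac12$ if $n$ is odd, and always if $n$ is even. Therefore, for all but $o(|\cN_k|)$ values of $n$,
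\[
\E_{z\in Z(n)}\nu_w(\Re z)=\prod_{p\le w}\sigma_p(n)+o(1).
\]

The $z_j$ are independent given $n$, and $\Prob(\cD)=1-o(1)$. So Lemma \ref{lem:count} gives
\[
\E[a^*\Pi(\nu_w)]=\Prob(\cA)\,\E\Big[a\prod_{p\le w}\sigma_p^s\Big]+o(1).
\]
Combine this with \eqref{eq:step1} and \eqref{eq:step2}. Let $x\to\infty$, and then let $w\to\infty$ and $\eta\to0$. We obtain \eqref{eq:target}, and Theorem \ref{thm:4} is proved. \qed

\section{Remarks on the revised conjecture}

The local factors can be checked against Daniel's theorem \cite{Da} that $\sum_{n\le x}\binom{r_1(n)}2\sim\frac98x/\log x$. Summing the main terms of Theorem \ref{thm:4} over $k$, with $s=2$ and $\rho=2$, gives the constant
\[
\frac32\prod_{p>2}\Big(1+\frac1{p^2}\Big)\Big(1-\frac{\chi(p)}p\Big)^{-2}=\frac98 .
\]
Numerically $\Psi_0$ is about $2.6$, whereas $\psi_0$ is about $0.98$. Our proofs use only the lower bound \eqref{eq:203}.

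The revised conjecture would follow from \eqref{eq:limit} if \eqref{eq:cond} were known for $R_j^-$ and every $s\ge3$. The only step that we cannot carry out in that case is \eqref{eq:step1}. Proposition \ref{prop:II} needs the $z_j$, after conjugation, to share a factor of norm at least $x^{1/2+\eta}$ or so. Two representations almost always do, and so do any number of representations of a typical $n$ with $P(n)>\sqrt x$. Three or more representations of a smoother integer need not. This accounts for the whole gap between the constants $0.77$ and $1.05$ in Theorem \ref{thm:1}.

\begin{thebibliography}{99}

\bibitem{Da} S. Daniel, \emph{On the sum of a square and a square of a prime}, Math. Proc. Cambridge Philos. Soc. \textbf{131} (2001), 1--22.

\bibitem{Er} P. Erd\H os, \emph{An asymptotic inequality in the theory of numbers}, Vestnik Leningrad. Univ. \textbf{15} (1960), 41--49.

\bibitem{Fo} K. Ford, \emph{The distribution of integers with a divisor in a given interval}, Ann. of Math. \textbf{168} (2008), 367--433.

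\bibitem{FI} \'E. Fouvry and H. Iwaniec, \emph{Gaussian primes}, Acta Arith. \textbf{79} (1997), 249--287.

\bibitem{Ga} P. X. Gallagher, \emph{On the distribution of primes in short intervals}, Mathematika \textbf{23} (1976), 4--9.

\bibitem{Go} H. Gou, \emph{Moments of the number of representations as sums of two prime squares}, arXiv:2607.08985.

\bibitem{GSS} A. Granville, C. Sabuncu and A. Sedunova, \emph{The multiplication table constant and sums of two squares}, Acta Arith. \textbf{214} (2024), 499--522; numbering as in arXiv:2308.14911.

\bibitem{GS1} B. Green and M. Sawhney, \emph{Primes of the form $p^2+nq^2$}, arXiv:2410.04189.

\bibitem{GS2} B. Green and M. Sawhney, \emph{The proportion of permutations fixing a $k$-set}, arXiv:2604.28116.

\bibitem{Ko} D. Koukoulopoulos, \emph{The distribution of prime numbers}, Grad. Stud. Math. 203, Amer. Math. Soc., 2019.

\bibitem{KKL} N. Kravitz, B. Kuca and J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

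\bibitem{Ku} B. Kuca, \emph{Multidimensional polynomial patterns over finite fields: bounds, counting estimates and Gowers norm control}, arXiv:2304.10793.

\bibitem{Le} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17995.

\bibitem{MTW} L. Matthiesen, J. Ter\"av\"ainen and M. Wang, \emph{Quantitative asymptotics for polynomial patterns in the primes}, arXiv:2405.12190.

\bibitem{Mi} T. Mitsui, \emph{Generalized prime number theorem}, Jap. J. Math. \textbf{26} (1956), 1--42.

\bibitem{Sa} C. Sabuncu, \emph{On the moments of the number of representations as sums of two prime squares}, Int. Math. Res. Not. (2024); arXiv:2307.11547.

\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, arXiv:2107.02158.

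\bibitem{Te} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, 3rd ed., Grad. Stud. Math. 163, Amer. Math. Soc., 2015.

\end{thebibliography}

\end{document}
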